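\documentclass[11pt, letterpaper]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,stmaryrd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\avg}[1]{\llbracket #1\rrbracket}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\by}{\mathbf y}

\title{Flag algebras cannot certify fractalizers or Tur\'an's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no plain flag algebra computation, of any size, bounds the inducibility of a graph on $k\ge3$ vertices by $k!/(k^k-k)$. This is the true value for the $5$-cycle and for almost all graphs, and Pippenger and Golumbic conjectured it for all cycles of length at least $5$. We also prove that no such computation gives the value conjectured by Tur\'an for the density of a complete $3$-graph. For the tetrahedron, the bound obtained from hypergraphs on $N$ vertices exceeds $5/9$ by at least $N^{-C}$.

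Both results persist if the inequalities of the method are combined nonlinearly. The proofs construct limit objects with some negative vertex weights, which satisfy every inequality available to the computation and beat the construction.

\noindent\textit{Keywords: inducibility, flag algebras, fractalizer, Tur\'an density, sums of squares}\\
\textit{Mathematics Subject Classification: 05C35, 05C65, 90C22}
\end{abstract}

\section{Introduction}

The \emph{inducibility} of a graph $H$ on $k$ vertices is the largest density of induced copies of $H$ that arbitrarily large graphs can approach. Pippenger and Golumbic~\cite{PG} showed that it is at least
\[
\lambda_k:=\frac{k!}{k^k-k}.
\]
Their construction is the \emph{iterated balanced blow-up}: split the vertices into $k$ almost equal parts, join the parts according to $H$, and repeat inside each part. They conjectured that it is optimal for $C_k$ when $k\ge5$. Kr\'al', Norin, and Volec~\cite{KNV} proved this up to a factor of two.

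Balogh, Hu, Lidick\'y, and Pfender~\cite{BHLP} settled the case $k=5$, where $\lambda_5=1/26$. Lidick\'y, Mattes, and Pfender~\cite{LMP} then found the extremal graphs of every order. Their theorem says that $C_5$ is almost a \emph{fractalizer}, that is, a graph whose only extremal graphs are its iterated balanced blow-ups. Almost all graphs are fractalizers by a result of Fox, Huang, and Lee~\cite{FHL}; see also Yuster~\cite{Yuster}. So are large Paley graphs of prime order, by recent work of Kiem and Wei~\cite{KW}.

Both proofs for $C_5$ begin with the flag algebras of Razborov~\cite{Raz}, and both need a stability argument to finish, because the semidefinite programs that have been solved do not reach $1/26$. Other problems with iterated extremal constructions were solved along the same lines~\cite{Rainbow,BLLP,LMP2}. The method has also stopped short on Tur\'an's conjecture~\cite{Turan} that a $3$-graph without a complete subgraph $K_t^3$ has edge density at most $1-4/(t-1)^2+o(1)$. For $t=4$ the conjectured value is $5/9$, while the computations of Razborov~\cite{Raz2} and Baber~\cite{Baber} give $0.561666$ and $0.5615$.

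Falgas-Ravry and Vaughan~\cite{FV} gave heuristic reasons to expect such failures. On the other hand, the bounds converge to the truth as the computation grows~\cite{LS}, and for many problems a finite computation is exact. In this paper, we show that for the problems above no finite computation is.

We identify a graph with its induced density, viewed as an element of the flag algebra $\mathcal A$. A \emph{square of order $N$} is an element $\avg{f^2}_\sigma$, where $\sigma$ is a type and $f$ is a real linear combination of $\sigma$-flags with at most $N$ vertices. Taking $f=\sigma$ shows that every graph on at most $N$ vertices is a square of order $N$, up to a positive factor. A plain computation with graphs on $N$ vertices uses only squares of order $N$. Call an algebra homomorphism $\phi:\mathcal A\to\mathbb R$ \emph{$N$-positive} if it is nonnegative on all of them.

\begin{defi}
Each of the following is a sense in which the method might prove an inequality $p\ge0$, where $p\in\mathcal A$.
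\begin{itemize}
\item[(P1)] The element $p$ is a sum of squares.
\item[(P2)] There is an $N$ such that $p+\eps$ is a sum of squares of order $N$ for every $\eps>0$.
\item[(P3)] There is an $N$ such that $\phi(p)\ge0$ for every $N$-positive homomorphism $\phi$.
\end{itemize}
\end{defi}

Property (P1) covers Razborov's Cauchy--Schwarz calculus. Indeed, sums of squares are closed under products and averaging, and the Cauchy--Schwarz inequality is a sum of squares by Lagrange's identity. Property (P2) says that some semidefinite program has the exact value. Property (P3) allows us to treat densities as real variables and to draw any conclusion that follows from the squares of order $N$. Applying $\phi$ to the relevant identities gives the next statement.

\begin{prop}
(P1) $\Rightarrow$ (P2) $\Rightarrow$ (P3). An identity $gp=p^{2m}+h$, where $g$ and $h$ are sums of squares, also implies (P3).
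\end{prop}

We rule out the weakest of these properties. Recall that a set of vertices is a \emph{module} if every other vertex is adjacent to all or none of it. A graph is \emph{prime} if it has no proper module with at least two vertices. Cycles of length at least $5$ are prime.

\begin{thm}\label{thm:ind}
For every graph $H$ on $k\ge3$ vertices, the inequality $H\le\lambda_k$ does not have (P3). If $H$ is prime and $\lambda$ is its density in any $\{0,1\}$-valued graphon, then $H\le\lambda$ does not have (P3).
\end{thm}

\begin{thm}\label{thm:turan}
Let $t\ge4$, and let $e$ be the edge density in the flag algebra of $K_t^3$-free $3$-graphs. The inequality $e\le1-4/(t-1)^2$ does not have (P3). For $t=4$, there is a constant $C$ such that for every $N\ge2$ some $N$-positive homomorphism has $e\ge5/9+N^{-C}$.
\end{thm}

The proof of Theorem~\ref{thm:ind} applies to other iterated constructions. Below, $K_4^-$ and $C_5^-$ are the $3$-graphs obtained by deleting one edge from $K_4^3$ and from the tight $5$-cycle.

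\begin{thm}\label{thm:other}
None of the following inequalities has (P3).
\begin{enumerate}
\item In oriented graphs, $\vec C_k\le\lambda_k$ for $k\ge4$, and $\vec P_k\le k!/((k+1)^{k-1}-1)$ for $k\ge3$.
\item In $3$-edge-colored complete graphs, the density of rainbow triangles is at most $2/5$.
\item In $C_5^-$-free $3$-graphs, $e\le1/4$.
\item In $K_4^-$-free $3$-graphs, $e\le2/7$.
\end{enumerate}
\end{thm}

The inequalities in item 1 come from conjectures in~\cite{LMP} and~\cite{CLP}. Those in items 2 and 3 are true~\cite{Rainbow,BLLP,LMP2}. Item 4 asserts that the construction of Frankl and F\"uredi~\cite{FF} is optimal.

Two natural strengthenings of the method also fail. One is to divide by a sum of squares, as in Hilbert's 17th problem. The other, from Razborov's differential method, is to assume that all vertices lie in equally many copies of $H$. This adds the relation $H^\bullet=H$, where $H^\bullet$ is the density of copies through a root vertex.

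\begin{thm}\label{thm:ext}
Let $H$ be a prime graph on $k\ge3$ vertices.
\begin{itemize}
\item[(a)] There are no sums of squares $g\ne0$ and $h$ with $g\cdot(\lambda_k-H)=h$.
\item[(b)] There is no identity $\lambda_k-H=h+\avg{g\cdot(H^\bullet-H)}$, where $h$ is a sum of squares and $g$ is a linear combination of flags with one root.
\item[(c)] In $K_4^3$-free $3$-graphs, there is no identity $5/9-e=h+\avg{g\cdot(e^\bullet-e)}$ with $g$ and $h$ as in (b).
\end{itemize}
\end{thm}

Hatami and Norine~\cite{HN} were the first to show that some true density inequalities have no proof by sums of squares, even with denominators. Blekherman, Raymond, Singh, and Thomas~\cite{BRST1,BRST2} found explicit examples, among them the Blakley--Roy inequality for odd paths. To our knowledge, failure at every order was not known for any of the problems considered here. Our results concern the method only. We neither prove nor disprove any of the conjectures.

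Each proof constructs a limit object with signed vertex weights. For Theorem~\ref{thm:ind}, we insert a tiny copy of $H$ next to a vertex and pay for it by giving that vertex a negative weight. For Theorem~\ref{thm:turan}, we add to Tur\'an's construction a few vertices whose degree falls short of $5/9$ by $(p-q)^2/9$, where $q$ is a parameter that flags cannot measure directly. Subtracting a small point mass is a standard device for truncated moment problems, and the second argument is in the spirit of Stengle's degree bound at a singular point~\cite{Stengle}. No computer is used.

\section{Proof of Theorems~\ref{thm:ind} and~\ref{thm:other}}

A \emph{structure} is a graph, an oriented graph, a $3$-edge-colored complete graph, or a $3$-graph. In the colored case, we regard one color as the non-edge. Let $r\in\{2,3\}$ be the size of an edge. The \emph{state} of an $r$-tuple records whether it is an edge, together with its direction or color.

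A set $M$ is a \emph{module} if the state of an $r$-tuple with exactly one entry in $M$ does not depend on that entry, and, when $r=3$, no edge has exactly two vertices in $M$. Prime structures are defined as for graphs. The directed cycles and paths in Theorem~\ref{thm:other}, the rainbow triangle, and the $3$-graph consisting of one edge are all prime.

A \emph{signed limit} is a measurable structure $U$ on a space $\Omega$, together with a finite signed measure $\mu$ of total mass $1$. It is a \emph{limit} if $\mu$ is a probability measure. Every tuple of points induces a labeled structure, with the convention that an $r$-tuple with a repeated point is a non-edge.

For a structure $F$ on $n$ vertices, let $F(U)$ be the $\mu^n$-measure of the $n$-tuples that induce a copy of $F$. For a $\sigma$-flag $F$ with $s$ roots and $j$ further vertices, and for $\bu\in\Omega^s$, let $F(\bu)$ be the $\mu^j$-measure of the tuples $\bw$ for which $(\bu,\bw)$ induces a copy of $F$ with roots $\bu$. The identities of the flag algebra use only Fubini's theorem and the total mass. Hence $F\mapsto F(U)$ is an algebra homomorphism, and
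\begin{equation}\label{eq:square}
\avg{f^2}_\sigma(U)=\int f(\bu)^2\,d\mu^s(\bu).
\end{equation}
We call $U$ $N$-positive if this homomorphism is. Limits are $N$-positive for every $N$.

For a structure $P$ on $m\ge2$ vertices, the iterated balanced blow-ups of $P$ converge to the following limit $U(P)$. Its space is $V(P)^{\mathbb N}$ with the uniform product measure. To find the state of an $r$-tuple, look at the first coordinate in which its entries do not all agree, and take the state that this coordinate has in $P$. Suppose that $H$ is prime, has $k$ vertices, and occurs $c$ times in $P$. In a tuple inducing $H$, the entries with a given value in the first non-constant coordinate form a proper module. So all $k$ values are distinct, and
\begin{equation}\label{eq:iter}
H(U(P))=\sum_{i\ge0}m^{i(1-k)}\,\frac{c\,k!}{m^k}=\frac{c\,k!}{m^k-m}.
\end{equation}

The next definition describes a point that can be imitated by independent sets.

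\begin{defi}
Let $U$ be a limit. A point $v$ of measure zero is an \emph{accumulation vertex} if for all $a,b\ge1$ and $\eps>0$ there is a set $Y\subseteq\Omega^a$ of positive measure with the following property. For every $\by\in Y$, the tuples
\[
(v,\by,\bw)\qquad\text{and}\qquad(v,v,\dots,v,\bw)
\]
induce the same labeled structure for all $\bw\in\Omega^b$ outside a set of measure at most $\eps$.
\end{defi}

Let $W$ be a finite structure with positive vertex weights of sum $x$. We form a signed limit $U_W$ on $\Omega\cup V(W)$. The vertices of $W$ keep their weights, and $\Omega$ gets the measure $\mu-x\delta_v$. An $r$-tuple inside $W$ has its state from $W$. Every other $r$-tuple has the state that it gets in $U$ when its entries from $W$ are replaced by $v$. Thus $V(W)\cup\{v\}$ is a module of total weight zero, and $v$ is isolated inside this module.

The following lemma is the key step. Its proof is given in Section~\ref{sec:lem}.

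\begin{lem}\label{lem:key}
Let $v$ be an accumulation vertex of a limit $U$. For every $N$ there is an $x_0>0$ such that $U_W$ is $N$-positive for every $W$ of total weight at most $x_0$.
\end{lem}

The insertion of $W$ can only increase the density of a prime structure.

\begin{lem}\label{lem:gain}
Let $H$ be a prime structure on $k\ge3$ vertices. Then $H(U_W)=H(U)+H(W)$, where $H(W)$ is the total weight of the $k$-tuples in $W$ that induce $H$.
\end{lem}

\begin{proof}
In a tuple inducing $H$, the positions with entries in $V(W)\cup\{v\}$ form a module. So there are $0$, $1$, or $k$ of them. Tuples of the first kind contribute $H(U)$. In the second kind, the induced structure does not depend on the special entry, so the contribution has the factor $x-x=0$. In the third kind no entry equals $v$, because a prime structure on at least three vertices has no isolated vertex. These tuples contribute $H(W)$.
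\end{proof}

It remains to find accumulation vertices.

\begin{lem}\label{lem:acc}
\begin{enumerate}
\item If $P$ is a $3$-graph, or if every vertex of $P$ has a non-neighbor, then every point of $U(P)$ is an accumulation vertex.
\item If $U$ is a $\{0,1\}$-valued graphon, then $U$ or its complement has an accumulation vertex.
\end{enumerate}
\end{lem}

\begin{proof}
For the first statement, let $v=(v_1,v_2,\dots)$. The set $B_i$ of points that agree with $v$ in the first $i$ coordinates is a module, and its measure tends to $0$. Let $Z_i$ consist of the points of $B_{i-1}$ whose $i$-th coordinate is a fixed vertex $v_i'\ne v_i$. If $r=2$, we choose $v_i'$ to be a non-neighbor of $v_i$.

Take $Y=Z_{i+1}\times\dots\times Z_{i+a}$. For $\by\in Y$, the points $v,y_1,\dots,y_a$ lie in $B_i$ and span no edge. So the two tuples in the definition induce the same structure whenever $\bw$ avoids $B_i$. For large $i$, this fails with probability at most $\eps$.

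For the second statement, write $\Gamma(u)$ for the neighborhood of $u\in[0,1]$. As $L^1[0,1]$ is separable, almost every $v$ has the property that all sets
\[
B(\delta)=\{u:\mu(\Gamma(u)\triangle\Gamma(v))\le\delta\},\qquad\delta>0,
\]
have positive measure. Fix such a $v$. These sets are nested, so after passing to the complement if necessary, $B(\delta)\setminus\Gamma(v)$ has positive measure for all $\delta>0$. Put
\[
\delta_1=\frac{\eps}{ab},\qquad Z_i=B(\delta_i)\setminus\Gamma(v),\qquad\delta_{i+1}=\min\Big\{\delta_i,\frac{\mu(Z_i)}{2a}\Big\}.
\]
Choose $y_i\in Z_i$ in the order $i=a,a-1,\dots,1$. When we choose $y_i$, each point already chosen is adjacent to at most a fraction $1/(2a)$ of $Z_i$. Hence the set $Y$ of independent tuples in $Z_1\times\dots\times Z_a$ has positive measure. For $\by\in Y$, the two tuples differ only if an entry of $\bw$ lies in some $\Gamma(y_i)\triangle\Gamma(v)$. This has probability at most $ab\delta_1=\eps$.
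\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ind}]
Let $H$ be prime, and let $U$ be a $\{0,1\}$-valued graphon. Complementation preserves primality and squares, so by Lemma~\ref{lem:acc} we may assume that $U$ has an accumulation vertex. Given $N$, let $W$ be a copy of $H$ with small positive weights. Then $U_W$ is $N$-positive by Lemma~\ref{lem:key}, and $H(U_W)>H(U)$ by Lemma~\ref{lem:gain}. This proves the second statement. By \eqref{eq:iter}, the choice $U=U(H)$ gives the first statement for prime $H$.

If $H$ is not prime, it has a module $M$ with $2\le|M|<k$. The tuples counted in \eqref{eq:iter} still induce $H$ in $U(H)$. A further set of positive measure is obtained by placing all of $M$ inside the part of one of its vertices, and each other vertex in its own part. So the inequality $H\le\lambda_k$ is false in this case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:other}]
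By \eqref{eq:iter}, each of the stated values is the density of a prime structure $H$ in some $U(P)$. In item 1, we take $P=\vec C_k$ and $P=\vec C_{k+1}$. In item 2, $P$ is a properly $3$-edge-colored $K_4$. In item 3, $P$ is a single edge. In item 4, $P$ is the $3$-graph of Frankl and F\"uredi with $6$ vertices and $10$ edges. Lemma~\ref{lem:acc} applies in each case, and we conclude as above with $W=H$.

For items 3 and 4, we must also check that $U_W$ avoids the forbidden subgraph. In any tuple, the entries from $V(W)\cup\{v\}$ form a module and span a $3$-partite $3$-graph. So the tuple induces a subgraph of an iterated blow-up of $P$. These blow-ups are $C_5^-$-free in item 3 and $K_4^-$-free in item 4; see~\cite{LMP2,FF}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}(a) and (b)]
Let $U=U(H)$. A prime graph has no universal vertex, so every point of $U$ is an accumulation vertex.

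For (a), fix any $v$. Write $g=\sum_Fc_F\,t(F,\cdot)$ in terms of homomorphism densities of graphs $F$ without isolated vertices, and let $m$ be the largest order of an $F$ with $c_F\ne0$. The functions $\hom(F,\cdot)$ are linearly independent~\cite[Chapter 5]{Lovasz}. So there is a weighted graph $W$ with
\[
\sum_{|F|=m}c_F\hom(F,W)\ne0.
\]
Adding a disjoint copy of $H$ with small weights, we may also assume that $H(W)>0$.

Multiply all weights of $W$ by $y>0$. Then $g(U_W)$ is a polynomial in $y$. The displayed sum is its coefficient of $y^m$, because no vertex of $F$ can be sent to $v$ when all of $F$ lies in $V(W)\cup\{v\}$. Hence $g(U_W)\ne0$ for all small $y$. By Lemmas~\ref{lem:key} and~\ref{lem:gain}, for small $y$ we have $g>0$, $h\ge0$, and $\lambda_k-H<0$ in $U_W$. This contradicts the identity.

For (b), choose $v$ with $g(v)\ge\int g\,d\mu$ in $U$. Let $W$ be a copy of $H$ with all weights $x/k$, and put $\gamma=k!/k^k$. The calculation in \eqref{eq:iter} shows that $H^\bullet=\lambda_k$ at every point of $U$. By the argument of Lemma~\ref{lem:gain}, in $U_W$ we have
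\[
H=\lambda_k+\gamma x^k,\qquad H^\bullet=\lambda_k\ \text{ on }\Omega,\qquad H^\bullet=\lambda_k+\gamma x^{k-1}\ \text{ on }V(W).
\]
The values of $g$ on $\Omega$ change by $O(x)$, and its values on $V(W)$ are $g(v)+O(x)$. Therefore
\[
\avg{g\cdot(H^\bullet-H)}(U_W)=\gamma x^k\Big(g(v)-\int g\,d\mu+O(x)\Big)\ge-O(x^{k+1}).
\]
For small $x$ we also have $h(U_W)\ge0$. The identity would give $-\gamma x^k\ge-O(x^{k+1})$, which is impossible.
\end{proof}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:lem}

For $0\le t\le N$, let $\mathcal V_t$ be the space of functions on $\Omega^t$ spanned by
\[
h_F(\bu)=\mu^j\{\bw\in\Omega^j:(v,\bu,\bw)\text{ induces }F\text{ in }U\},
\]
where $t+j\le N$ and $F$ is a labeled structure on $1+t+j$ vertices. This is a finite-dimensional space of bounded functions. It is closed under permuting the coordinates, and it does not depend on $W$.

\begin{claim}\label{claim:dom}
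There is a $K\ge1$ such that for all $t\le N$ and $G\in\mathcal V_t$,
\[
\int G^2\,d(\mu+\delta_v)^t\le K\int G^2\,d\mu^t.
\]
\end{claim}

\begin{proof}
Both sides are positive semidefinite quadratic forms on a finite-dimensional space. So it is enough to show that the left side vanishes whenever the right side does.

Suppose that $G=\sum_Fc_Fh_F$ vanishes $\mu^t$-almost everywhere, and let $1\le a\le t$. By Fubini's theorem, almost every $\by\in\Omega^a$ has $G(\by,\bu')=0$ for almost all $\bu'\in\Omega^{t-a}$. Given $\eps>0$, take the set $Y$ from the definition of an accumulation vertex, with $b=N$. As $Y$ has positive measure, it contains such a $\by$. For each $F$,
\[
\int|h_F(v,\dots,v,\bu')-h_F(\by,\bu')|\,d\mu^{t-a}(\bu')\le\eps.
\]
Thus $\int|G(v,\dots,v,\bu')|\,d\mu^{t-a}\le\eps\sum_F|c_F|$. Since $\eps$ is arbitrary, this integral is zero. The same holds for any other choice of the $a$ coordinates equal to $v$. Expanding $(\mu+\delta_v)^t$ proves the claim.
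\end{proof}

Let $x_0=1/K$, let $W$ have total weight $x\le x_0$, and let $f$ be a linear combination of $\sigma$-flags with at most $N$ vertices. We split the integral \eqref{eq:square} for $U_W$ according to which roots lie in $W$, and at which vertices. Fix one such choice, which has positive weight. Then $f$ becomes a function $G(\bu)$ of the remaining $t$ roots $\bu\in\Omega^t$.

We have $G\in\mathcal V_t$. Indeed, in computing $G(\bu)$, each non-root vertex of a flag is placed at a vertex of $W$, is placed at $v$, or is drawn from $\mu$. Fix the placements of the first two kinds, and let $\bw$ list the vertices of the third kind. By the definition of $U_W$, the structure induced by the whole tuple is now determined by the structure that $(v,\bu,\bw)$ induces in $U$. This holds for every $\bu\in\Omega^t$, including tuples with entries equal to $v$. So $G$ is a linear combination of the functions $h_F$.

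Finally, expand $(\mu-x\delta_v)^t$. Every term other than $\mu^t$ has a coefficient of absolute value at most $x$. By Claim~\ref{claim:dom},
\[
\int G^2\,d(\mu-x\delta_v)^t\ge\int G^2\,d\mu^t-x\int G^2\,d(\mu+\delta_v)^t\ge(1-xK)\int G^2\,d\mu^t\ge0.
\]
Summing over the choices of roots in $W$ gives $\avg{f^2}_\sigma(U_W)\ge0$. \qed

\section{Proof of Theorem~\ref{thm:turan}}

We begin with $t=4$. Tur\'an's construction has three equal parts $V_0,V_1,V_2$. Its edges are the triples of types $012$, $001$, $112$, and $220$. It is $K_4^3$-free and has density $5/9$.

For $B\subseteq V_0$ and $T\subseteq V_2$, let $\mathcal L(B,T)$ be the graph consisting of
\begin{itemize}
\item all pairs between $V_0\setminus B$ and $V_1$, and all pairs between $V_1$ and $V_2$,
\item all pairs inside $V_2$ that are not contained in $T$,
\item all pairs inside $V_0$ that meet $B$, and all pairs between $B$ and $T$.
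\end{itemize}
Note that $\mathcal L(\emptyset,\emptyset)$ is the link of a vertex of $V_0$.

\begin{lem}\label{lem:link}
Adding a vertex with link $\mathcal L(B,T)$ creates no $K_4^3$. If $B$ and $T$ are fractions $p$ and $q$ of their parts, then the limiting density of $\mathcal L(B,T)$ is
\[
\frac59-\frac{(p-q)^2}9.
\]
\end{lem}

\begin{proof}
We check that no triangle of $\mathcal L(B,T)$ is an edge of the construction. A triangle of type $012$ or $001$ has a vertex in $B$, but $B$ has no neighbor in $V_1$. There is no triangle of type $112$, as $V_1$ is independent. A triangle of type $220$ has two vertices in $T$, which is also independent. The density is
\[
\frac19\Big(2(1-p)+2+(1-q^2)+\big(1-(1-p)^2\big)+2pq\Big)=\frac{5-(p-q)^2}9.\qedhere
\]
\end{proof}

We will give the parameters $(p,q)$ a signed distribution under which $(p-q)^2$ has negative mean. This is possible because $\mathcal L(\emptyset,T)=\mathcal L(\emptyset,\emptyset)$ when $|T|\le1$, so that a flag rooted at the new vertex has no term linear in $q$ alone.

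For a polynomial $h(p,q)$, write $[1]h$, $[p]h$, $[q]h$, and $[pq]h$ for the corresponding coefficients, and $\int h$ for its integral over $[0,1]^2$.

\begin{lem}\label{lem:func}
Let $N\ge2$ and $L\ge1$. There are $1\le L_1,L_2\le(LN)^{O(1)}$ such that the functional
\[
\Lambda(h)=\int h+L\,[pq]h+L_1\big([p]h+[q]h\big)+L_2\,[1]h
\]
has the following property. Let $w=p^aq^b(1-p)^{a'}(1-q)^{b'}$ and $h$ both have degree at most $N$. If $a+b\ge1$ or $[q]h=0$, then $\Lambda(wh^2)\ge0$.
\end{lem}

\begin{proof}
Put $h_0=[1]h$. If $a+b\ge2$, then $wh^2$ has no term of degree at most one, and $[pq](wh^2)$ is $0$ or $h_0^2$. So assume that $a+b\le1$.

Let $M$ be the maximum of $|h|$ on the square $S=[0,\frac1{2N}]^2$. Markov's inequality says that a polynomial of degree at most $N$, bounded by $M$ on an interval of length $\ell$, has derivative at most $2N^2M/\ell$ there. So the partial derivatives of $h$ are at most $4N^3M$ on $S$. Applying this twice, the four coefficients named above are at most $16N^6M$ in absolute value. Moreover, $|h|\ge M/2$ on a subsquare of $S$ with side $1/(16N^3)$. As $w\ge\frac12p^aq^b$ on $S$, we obtain
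\begin{equation}\label{eq:markov}
\int wh^2\ge cN^{-9}M^2
\end{equation}
for an absolute constant $c>0$.

Suppose that $a+b=1$. By symmetry, let $a=1$. Then $[pq](wh^2)=h_0(2[q]h-b'h_0)$, and so
\[
\Lambda(wh^2)=\int wh^2+L_1h_0^2+h_0\xi,\qquad|\xi|\le LN^{O(1)}M.
\]
By \eqref{eq:markov} and the AM--GM inequality, this is nonnegative for a suitable $L_1\le(LN)^{O(1)}$.

Now suppose that $a=b=0$ and $[q]h=0$. The expansions of $[p](wh^2)$, $[q](wh^2)$, and $[pq](wh^2)$ contain only one term without the factor $h_0$. This term is $2[p]h\cdot[q]h$, which vanishes. Hence
\[
\Lambda(wh^2)=\int wh^2+L_2h_0^2+h_0\xi,\qquad|\xi|\le(L+L_1)N^{O(1)}M.
\]
Again this is nonnegative for a suitable $L_2\le(LN)^{O(1)}$.
\end{proof}

Evaluations at points of $[0,1]^2$ span the dual of the space of polynomials of degree at most $3N$. So there is a finitely supported signed measure $\nu$ on $[0,1]^2$ that agrees with $\Lambda/(1+L_2)$ on this space. It has total mass $1$, and
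\begin{equation}\label{eq:delta}
\delta:=-\int(p-q)^2\,d\nu=\frac{2L-1/6}{1+L_2}>0.
\end{equation}

For $0<\alpha<1$, we define a signed distribution on the $3$-graphs with any given finite vertex set. Independently, each vertex is \emph{old} and lies in $V_i$ with weight $(1-\alpha)/3$ for $i=0,1,2$, or is \emph{new} with parameters $(p,q)$ with weight $\alpha\nu(p,q)$. Each new vertex \emph{marks} each vertex of $V_0$ with probability $p$ and each vertex of $V_2$ with probability $q$. All marks are independent.

The old vertices span Tur\'an's construction. The link of a new vertex among the old vertices is $\mathcal L(B,T)$, where $B$ and $T$ are the sets it has marked. No edge contains two new vertices. By Lemma~\ref{lem:link}, every outcome is $K_4^3$-free.

This distribution is invariant under permutations, consistent under deleting vertices, and multiplicative over disjoint vertex sets. So it defines a homomorphism $\phi$ of the flag algebra of $K_4^3$-free $3$-graphs.

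\begin{claim}\label{claim:pos}
The homomorphism $\phi$ is $N$-positive.
\end{claim}

\begin{proof}
Let $f$ be a linear combination of $\sigma$-flags with at most $N$ vertices. Given the parts, parameters, and marks of the roots among themselves, disjoint sets of further vertices behave independently. So, as in \eqref{eq:square}, $\phi(\avg{f^2}_\sigma)$ is the signed mean of the square of the conditional value of $f$.

Fix which roots are new, the parts of the old roots, and the marks among the roots. These data determine the $3$-graph on the roots. Let the new roots have parameters $(p_i,q_i)$ for $1\le i\le m$. The probability of the marks made by the $i$-th new root is a polynomial $w_i(p_i,q_i)$ of the form in Lemma~\ref{lem:func}. The conditional value of $f$ is a real polynomial $h$, of degree at most $N$ in each pair $(p_i,q_i)$. Up to a positive factor, our choices contribute
\begin{equation}\label{eq:tensor}
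\int h^2\prod_{i=1}^mw_i\,d\nu^m.
\end{equation}

Suppose that the $i$-th new root has marked no root, and set $p_i=0$. With probability $1-O(q_i^2)$ it marks at most one further vertex, and then the $3$-graph is the same as if it had marked none. So, as a polynomial in $(p_i,q_i)$, $h$ has no term in the monomial $q_i$, whatever the other parameters are.

Let $\mathcal P_i$ be the space of polynomials in $(p_i,q_i)$ of degree at most $N$, with the added condition $[q_i]=0$ if the $i$-th new root has marked no root. We have shown that $h\in\mathcal P_1\otimes\dots\otimes\mathcal P_m$. By Lemma~\ref{lem:func}, the form $g\mapsto\int w_ig^2\,d\nu$ is positive semidefinite on $\mathcal P_i$. The expression \eqref{eq:tensor} is the tensor product of these forms, evaluated at $h$, and hence it is nonnegative.
\end{proof}

By Lemma~\ref{lem:link} and \eqref{eq:delta},
\begin{equation}\label{eq:edge}
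\phi(e)=\frac59(1-\alpha)^3+3\alpha(1-\alpha)^2\,\frac{5+\delta}9=\frac59(1-3\alpha^2+2\alpha^3)+\frac{\alpha\delta}3(1-\alpha)^2.
\end{equation}
Take $L=1$, so that $N^{-O(1)}\le\delta\le1$, and take $\alpha=\delta/10$. Then $\phi(e)\ge5/9+\delta^2/100$. This proves Theorem~\ref{thm:turan} for $t=4$.

For $t=5$, start with two equal parts $V_0,V_1$ and all triples that meet both. A new vertex marks $B\subseteq V_0$ and $T\subseteq V_1$ with probabilities $p$ and $q$. Its link consists of the pairs between $V_0\setminus B$ and $V_1$, the pairs inside $V_1$ not contained in $T$, the pairs inside $V_0$ that meet $B$, and the pairs between $B$ and $T$.

A $K_5^3$ would consist of one new vertex and two vertices from each part. One of the two in $V_0$ would lie in $B$. Then both vertices in $V_1$ would lie in $T$, which is impossible. The link has density $(3-(p-q)^2)/4$, and again it does not depend on $T$ when $B=\emptyset$ and $|T|\le1$. So the proof of Claim~\ref{claim:pos} applies, and
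\[
\phi(e)=\frac34+\frac{3\alpha\delta}4+O(\alpha^2)>\frac34
\]
for small $\alpha$.

To pass from $t$ to $t+2$, add one more part of weight $\beta=2/(t+1)$, and multiply all other weights by $1-\beta$. The added part spans no edge, and every triple that meets both it and the rest is an edge. The result is $K_{t+2}^3$-free. The added vertices are never marked, so the proof of Claim~\ref{claim:pos} is unchanged. If the density of non-edges was less than $4/(t-1)^2$, it is now less than
\[
(1-\beta)^3\,\frac4{(t-1)^2}+\beta^3=\frac4{(t+1)^2}.
\]
This proves Theorem~\ref{thm:turan}. \qed

\begin{proof}[Proof of Theorem~\ref{thm:ext}(c)]
Suppose that the identity holds. Choose $N$ larger than the orders of the squares in $h$ and of the flags in $g$. We apply the homomorphism $\phi$ for $t=4$, with $L$ fixed and $\alpha\to0$.

By symmetry, $g$ takes a single value $g_0$ on Tur\'an's construction. As $\avg{e^\bullet-e}=0$, we may replace $g$ by $g-g_0$. At an old root, both $g-g_0$ and $e^\bullet-e$ are $O(\alpha)$. At a new root,
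\[
g-g_0=\psi(p,q)+O(\alpha)\qquad\text{and}\qquad e^\bullet-e=-\frac{(p-q)^2}9+O(\alpha).
\]
Here $\psi$ is a polynomial of degree at most $N$ that does not depend on $L$. Also $\psi(0,0)=0$, since $\mathcal L(\emptyset,\emptyset)$ is the link of an old vertex.

Now $\phi(h)\ge0$ by Claim~\ref{claim:pos}. Using \eqref{eq:edge} and comparing the terms of first order in $\alpha$, we get
\[
\frac13\Lambda\big((p-q)^2\big)\ge-\frac19\Lambda\big(\psi\cdot(p-q)^2\big).
\]
The left side equals $(1/6-2L)/3$. The polynomial on the right has no term of degree at most two, so the right side does not depend on $L$. This is a contradiction for large $L$.
\end{proof}

\section{Further Directions}

Our theorems do not exclude proofs that combine flag algebras with other arguments. The signed limit $U_W$ contains a module that is better than the extremal construction on the same total weight. This is what the stability and induction arguments in~\cite{BHLP,LMP} forbid, and Theorem~\ref{thm:ind} shows that some input beyond sums of squares was necessary. Similarly, Razborov~\cite{Raz2} obtained exactly $5/9$ by also forbidding four vertices that span exactly one edge. Our new vertices create such sets.

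An iterated extremal construction is not an obstacle by itself. The iterated blow-ups of $\vec C_3$ have the largest possible limiting density $1/4$ of cyclic triangles, and the usual proof of this bound is a sum of squares. In this case $U(\vec C_3)$ is a tournament and has no accumulation vertex. For undirected graphs, Theorem~\ref{thm:ind} leaves only one possibility for an exact computation with a prime graph: no extremal graphon can be $\{0,1\}$-valued.

\begin{ques}
Is there a prime graph $H$ on at least four vertices for which $H\le\mathrm{ind}(H)$ has (P3)?
\end{ques}

Our bound on the error is polynomial in $N$ for the tetrahedron, but Lemma~\ref{lem:key} gives no rate. A bounded number of roots can single out one part of a blow-up, which suggests that the error for $C_5$ is much smaller.

\begin{ques}
Does the flag algebra bound of order $N$ for the inducibility of $C_5$ converge to $1/26$ exponentially fast in $N$?
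\end{ques}

\end{document}
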